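# Prime-to-$p$ fundamental groups of projective varieties that do not come from characteristic zero

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $p$ and $\ell$ be distinct primes. We construct a smooth projective surface over $\overline{\mathbb F}_p$ whose pro-$\ell$ fundamental group is not that of any compact Kähler manifold or smooth quasi-projective complex variety. The same holds for all its finite étale covers. Thus the prime-to-$p$ fundamental group of a smooth projective variety need not come from characteristic $0$. We also realize profinite completions of cocompact lattices in $p$-adic groups, including groups of types $G_2$, $F_4$, and $E_8$, as fundamental groups of smooth projective surfaces over $\overline{\mathbb F}_p$. Consequently the characteristic $p$ analogue of a conjecture of Carlson and Toledo is false.

**Key words**: fundamental groups, Kähler groups, abelian schemes, unitary Shimura varieties, buildings, and arithmetic lattices.

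**MSC 2020**: Primary 14F35, 14G17, 14G35, 11G18, 20E18, and 32Q15.

## §1. Introduction

Let $p$ and $\ell$ be distinct primes. Let $k$ be an algebraic closure of $\mathbb F_p$. For a discrete or profinite group $\Gamma$, let $\widehat\Gamma$, $\Gamma^{(\ell)}$, and $\Gamma^{(p')}$ be its profinite, pro-$\ell$, and prime-to-$p$ completions. We write $\pi_1$ for the étale fundamental group of a scheme of characteristic $p$ and for the topological fundamental group of a complex manifold. Varieties and manifolds are connected.

**1.1. Definition.** A pro-$\ell$ group is *of complex origin* if it is isomorphic to $\pi_1(Y)^{(\ell)}$, where $Y$ is a compact Kähler manifold or a smooth quasi-projective complex variety. Prime-to-$p$ groups of complex origin are defined in the same way.

Let $S$ be a smooth projective variety over $k$. If $S$ lifts to characteristic $0$, then $\pi_1(S)^{(p')}$ is of complex origin, by Grothendieck's specialization theorem ([16], Exp. X). As not all varieties lift [30], one is led to ask whether $\pi_1(S)^{(p')}$ is nevertheless always of complex origin. This paper has two goals: (i) to answer this question negatively in every characteristic, and (ii) to realize in characteristic $p$ lattices which are known, or conjectured, not to be Kähler groups.

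**1.2. Basic Theorem.** *There exists a smooth projective surface $S$ over $k$ such that for every connected finite étale cover $S'$ of $S$, neither $\pi_1(S')^{(\ell)}$ nor $\pi_1(S')^{(p')}$ is of complex origin.*

Let $G$ be a simply connected, absolutely almost simple group over $\mathbb Q$ of absolute rank $r\ge2$. We assume that $G(\mathbb R)$ is compact and that $G_{\mathbb Q_p}$ is split. Let $F$ be a totally real field of degree $f$ in which $p$ is inert, and let $\mathbb A_F^p$ be its ring of finite adèles away from $p$. If $K$ is a compact open subgroup of $G(\mathbb A^p_F)$, then $\Gamma:=G(F)\cap K$ is a cocompact lattice in $G(F_p)$.

**1.3. Theorem.** *There exists $f_0=f_0(G,p)$ with the following property. If $f\ge f_0$ and $K$ is sufficiently small, then there exist a smooth projective surface $S$ over $k$ and epimorphisms*
$$\widehat\Gamma\twoheadrightarrow\pi_1(S)\twoheadrightarrow K$$
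*whose composite is the natural one. They are isomorphisms if $G$ is of type $B_r$, $C_r$, $D_r$ with $r\ge5$, $E_7$, $E_8$, $F_4$, or $G_2$.*

**1.4. Corollary.** *Each of the split real groups $G_2(\mathbb R)$, $F_4(\mathbb R)$, and $E_8(\mathbb R)$ contains a cocompact lattice $\Gamma'$ such that $\Gamma'^{(p')}\simeq\pi_1(S)^{(p')}$ for some smooth projective surface $S$ over $k$.*

Arapura showed that several known restrictions on Kähler groups also hold for the groups $\pi_1(S)^{(p')}$ (see [4] and [5]). Esnault, Srinivas, and Stix found a variety whose full fundamental group obstructs lifting [15]. It is the quotient of a liftable variety by a finite group of order divisible by $p$, so their obstruction disappears on a finite étale cover. We know of no earlier example in which the prime-to-$p$ quotient was shown not to be of complex origin.

Klingler proved that lattices in simple $p$-adic groups are not Kähler groups [20]. Carlson and Toledo conjectured the same for cocompact lattices in noncompact simple real groups which are not of hermitian type (see [11] and [2]). Theorem 1.3 and Corollary 1.4 show that neither statement carries over to étale fundamental groups in characteristic $p$.

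Our method uses tensor products of abelian schemes with unitary structure. In characteristic $0$ such a product is an abelian scheme only if the factors vary at different real places. Modulo an inert prime, Frobenius permutes these places, so a local system can be tensored with itself. This idea is due to Bültel. He used it to construct abelian schemes with prescribed monodromy and moduli spaces without complex points [10]; see also Helm [18]. For the Basic Theorem we show that such a monodromy is visible in the pro-$\ell$ fundamental group of the total space. A pro-$\ell$ detection of fibrations over curves was used earlier, for a lifting problem, by van Dobben de Bruyn [14]. For Theorem 1.3 we construct a moduli space for $G$ whose one dimensional strata form a quotient of a Bruhat–Tits building, and we show that these strata carry the fundamental group. The use of supersingular loci to control fundamental groups goes back to Ihara [19].

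Section 2 treats the tensor products and some local group theory. Section 3 constructs the moduli space. Section 4 contains the proofs of the three results. The Basic Theorem needs only Subsections 2.1 to 2.3, 4.1, and 4.2.

## §2. Preliminaries

Subsections 2.1 and 2.2 introduce unitary moduli schemes. Proposition 2.3 and Lemma 2.4 concern tensor products. Subsections 2.5 to 2.7 prepare for Section 3.

**2.1. Notations and conventions.** Let $W:=W(k)$ and $L:=W[1/p]$. Let $\sigma$ be the Frobenius endomorphism of any Witt ring. We fix an embedding $L\hookrightarrow\mathbb C$.

Let $F$ be as in Section 1. Let $E$ be its composite with an imaginary quadratic field in which $p$ splits. Let $\mathfrak P$ and $\bar{\mathfrak P}$ be the primes of $E$ above $p$. We list the embeddings $E\hookrightarrow L$ that induce $\mathfrak P$ as $\tau_i=\sigma^i\tau_0$, with $i\in\mathbb Z/f$.

A subset $\Phi$ of $\mathbb Z/f$ defines the CM type $\{\tau_i\mid i\in\Phi\}\cup\{\bar\tau_i\mid i\notin\Phi\}$. As $p$ is unramified in $E$, there exists an abelian scheme $A_0$ over $W$ with complex multiplication by $O_E$ of this type and with a compatible prime-to-$p$ polarization. We fix one. Homomorphisms of abelian schemes are always $E$-linear.

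**2.2. Unitary moduli schemes.** A *unitary abelian scheme* of rank $d$ over a $W$-scheme is an abelian scheme $A$ of dimension $df$, taken up to prime-to-$p$ isogeny, with an action of $O_E$ and a prime-to-$p$ polarization that induces complex conjugation on $E$.

Exactly one of $\tau_i$ and $\bar\tau_i$ lies outside the CM type. Let $n_i$ be its multiplicity in $\operatorname{Lie}(A)$. We call $n=(n_i)$ the *type* of $A$ and $\{i\mid n_i\ne0\}$ its *support*.

Let $H^p(A):=\operatorname{Hom}_E(V^pA_0,V^pA)$, where $V^p$ is the rational prime-to-$p$ Tate module. It is a local system of hermitian $\mathbb A_E^p$-modules. For a hermitian $\mathbb A_E^p$-module $H$, let $\mathcal M(H,n)$ be the moduli scheme over $W$ of pairs formed by an $A$ of type $n$ and an isometry $H\simeq H^p(A)$. The unitary group $U(H)$ acts on it. The quotients by small compact open subgroups, which we call its finite levels, are smooth and quasi-projective over $W$ (cf. [21], §5 and [28]). The determinant of the Hodge bundle is ample on them.

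Over a $k$-scheme we also have the crystal
$$\mathbb D(A):=\mathcal Hom_{O_E}(H^1_{\rm crys}(A),H^1_{\rm crys}(A_0))=\bigoplus_i(D_i\oplus D_i^*).$$
Here $D_i$ is the $\tau_i$-part, and the polarizations identify the $\bar\tau_i$-part with its dual. Let $\varphi$ be the Frobenius of $\mathbb D(A)[1/p]$. Over a perfect ring $R$ we get a chain of $W(R)$-lattices
$$\Lambda_i(A):=\varphi^{-i}(D_i)\subset D_0[1/p],\qquad 0\le i\le f.\tag{1}$$
We have $\Lambda_i(A)\subseteq\Lambda_{i+1}(A)$ if $i\in\Phi$, and the opposite inclusion otherwise. In both cases the quotient is a projective $R$-module of rank $n_i$.

**2.2.1. Lemma.** *If some $n_i$ is $0$, then the finite levels of $\mathcal M(H,n)$ are projective over $W$.*

*Proof:* This is an easy case of the projectivity theorem of Vasiu ([33], Corollary 4.3). By the valuative criterion and semistable reduction, it suffices to exclude a nonzero torus in the special fibre of a semiabelian model. The character group of such a torus is a nonzero projective $O_E$-module. Hence every embedding of $E$ occurs in its Lie algebra. But one embedding does not occur in the Lie algebra of the model. $\square$

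**2.3. Proposition.** *Let $H$ and $H'$ have ranks $d$ and $d'$. We assume that the supports of $n$ and $n'$ are disjoint and that their union is not $\mathbb Z/f$.*

**(a)** *There exists a $U(H)\times U(H')$-equivariant morphism*
$$\mathcal M(H,n)\times_W\mathcal M(H',n')\to\mathcal M(H\otimes H',d'n+dn'),\qquad(A,A')\mapsto A\boxtimes A'.$$

**(b)** *On the special fibre there exists an equivariant isomorphism of $F$-isocrystals $\mathbb D(A\boxtimes A')\simeq\mathbb D(A)\otimes_E\mathbb D(A')$.*

*Both are compatible with direct products in each variable and with the identity $A\boxtimes A_0=A$.*

*Proof:* Over $\mathbb C$, let $H(A):=\operatorname{Hom}_{O_E}(H_1(A_0,\mathbb Z_{(p)}),H_1(A,\mathbb Z_{(p)}))$. It is a self-dual hermitian module with a Hodge structure of weight $0$. The Hodge structure amounts to giving, at the $i$-th real place of $F$, an orthogonal decomposition into a positive part of dimension $d-n_i$ and a negative part of dimension $n_i$. The positive part is of type $(0,0)$. By Riemann's theorem these data are equivalent to $A$.

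At each real place, one of $H(A)$ and $H(A')$ is positive definite and of type $(0,0)$. Thus $H(A)\otimes H(A')$ is again of this kind. This defines $A\boxtimes A'$ and an isometry of Hodge structures
$$\beta:H(A\boxtimes A')\simeq H(A)\otimes H(A').$$
The resulting maps between finite levels are holomorphic. They are algebraic by Lemma 2.2.1.

The class $\beta$ is an absolute Hodge class ([12], Theorem 2.11). So its conjugate by $\rho\in\operatorname{Aut}(\mathbb C/L)$ is again an isometry of Hodge structures, integral at $p$ and compatible with the level structures. Hence $\rho(A\boxtimes A')=\rho A\boxtimes\rho A'$. Therefore the morphism and the de Rham component of $\beta$ descend to $L$.

We extend the morphism to $W$ by the argument of [33], Proposition 4.4.1. At finite level the source is smooth and the target is projective, so the morphism extends outside a closed subset of codimension at least $2$. The abelian scheme extends across this subset by the purity theorem for smooth $W$-schemes ([32], Theorem 1.3; see also [34]). Its endomorphisms, polarization, and level structure extend by normality. This proves (a).

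The de Rham component of $\beta$ is horizontal, and it extends over $W$ after multiplication by a power of $p$. So it defines an isomorphism of isocrystals. This commutes with Frobenius at the $W$-points that are defined over number fields ([24], Theorem 4.14; [9]). There is such a point in each residue disc, so it commutes with Frobenius everywhere. This proves (b). The compatibilities hold over $\mathbb C$, and hence over $W$ by flatness. $\square$

**2.4. Lemma.** *Let $(A,A')$ be a point of the source of 2.3 (a) with values in a connected $k$-scheme. Let $x:A_0\to A'$ be a quasi-homomorphism. Then there exists a quasi-homomorphism $A\to A\boxtimes A'$ that induces $1\otimes x$ on $H^p$ and on $\mathbb D$.*

*Proof:* Let $A'':=A_0\times A'$, so that $A\boxtimes A''=A\times(A\boxtimes A')$. Let $\mathcal E$ be the $E$-subspace of $\operatorname{End}_E(A'')\otimes\mathbb Q$ formed by those $g$ for which $1\otimes g$ is induced by a quasi-endomorphism of $A\boxtimes A''$. It suffices to show that $\mathcal E$ is the whole algebra.

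Let $g$ be a prime-to-$p$ quasi-isogeny that preserves the polarization. Its adelic realization $g^p$ fixes the moduli point of $A''$. By equivariance, $1\otimes g^p$ fixes the moduli point of $A\boxtimes A''$, so it is induced by a quasi-isogeny. The equivariance in 2.3 (b) shows that this quasi-isogeny acts on $\mathbb D$ as $1\otimes g$. Thus $g\in\mathcal E$.

If $z$ is an endomorphism which is skew for the Rosati involution, this applies to $(1+tz)(1-tz)^{-1}$ for all $t\in p\mathbb Z$. Differentiating at $t=0$ gives $z\in\mathcal E$. The skew elements span the algebra over $E$. $\square$

**2.5. Tensors.** Let $G$ be as in Section 1. Let $V$ be a faithful representation of $G$ over $\mathbb Q$, of dimension $d$, with an invariant positive definite quadratic form. We choose a finite family $m$ of tensors $m_\alpha\in V^{\otimes a_\alpha}$, with $1\le a_\alpha\le N$, that contains the dual of the quadratic form and whose stabilizer in $\mathrm{GL}_V$ is $G$. The stabilizer of $m$ in the unitary group of $V\otimes E$ is then $G_F$.

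Let $m^*$ be the corresponding family of tensors of $V^*$, and let $\mathbf m:=(m,m^*)$. The $\mathrm{GL}_V$-orbit of $\mathbf m$ is closed, because over $\mathbb C$ it is the complexification of an orbit of a compact unitary group [8].

Let $\mathcal G$ be the Chevalley model of $G$ over $\mathbb Z_p$. Let $\Lambda$ be a $\mathcal G$-stable lattice of $V\otimes\mathbb Q_p$. Then $\mathcal G$ is a closed subgroup of $\mathrm{GL}_\Lambda$ ([27], Corollary 1.3), and $\mathrm{GL}_\Lambda/\mathcal G$ is affine ([1], Corollary 9.7.7).

**2.6. Fact.** *Let $R$ be a perfect $k$-algebra. Let $D$ be a projective $W(R)$-module of rank $d$, with a family $\mathbf m_D$ of tensors of $D[1/p]$ of the same shape as $\mathbf m$. The geometric points at which $(D,\mathbf m_D)$ becomes isomorphic to $(\Lambda,\mathbf m)$ form a closed subset of $\operatorname{Spec}R$. If this subset is all of $\operatorname{Spec}R$, then $\mathbf m_D$ defines a reduction of $D$ to $\mathcal G$.*

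*Proof:* We can assume that $D$ is free. The family $\mathbf m_D$ lies in the closed orbit $\mathrm{GL}_V/G$ if and only if finitely many elements of $W(R)[1/p]$ vanish. It is then an integral point of the affine scheme $\mathrm{GL}_\Lambda/\mathcal G$ if and only if finitely many other elements are integral. Both conditions say that certain Witt coordinates vanish. So they are closed and can be tested at points. $\square$

In the last case of the Fact we call $(D,\mathbf m_D)$ a *$G$-lattice*.

**2.7. Galleries.** We use the Witt vector loop group $LG(R)=G(W(R)[1/p])$ on perfect $k$-algebras (see [35] and [7]). Let $I$ be the standard Iwahori subgroup of $L^+\mathcal G$. Points of $LG/I$ are called *alcoves*. Each of the $r+1$ simple affine reflections $s$ defines a parahoric subgroup $P_s$, and $P_s/I$ is a perfect projective line.

Let $s_1\cdots s_l$ be the word obtained by writing the list of all simple affine reflections three times. It contains, as subwords, reduced expressions for the longest elements of all the rank two parabolic subgroups. These subgroups are finite, as $r\ge2$.

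A *gallery* is a sequence $(c_0,\dots,c_l)$ of alcoves such that $c_{i-1}$ and $c_i$ have the same image in $LG/P_{s_i}$. The galleries with $c_0=I$ form an iterated $\mathbb P^1$-bundle $Y$. The group $I$ acts on $Y$ through a quotient which is perfectly of finite type. The equation $c_{i-1}=c_i$ is the zero locus of an invariant section of an equivariant line bundle.

We cover $Y$ by finitely many perfect affine spaces with coordinates $t_1,\dots,t_l$. On each of them the locus $c_{i-1}=c_i$ is either empty or given by $t_i=0$, and we have $c_l=\theta I$ for some
$$\theta\in G(W(k[t_1,\dots,t_l])[1/p]).\tag{2}$$
Namely, $\theta$ is a product of Weyl group representatives and of affine root elements with Teichmüller parameters.

For each $s$ we choose a lattice $\Lambda^s\subseteq\Lambda$ stable under $P_s$. The $I$-stable lattices $\Lambda^s+p^j\Lambda$ lead from $\Lambda$ down to $\Lambda^s$. Using them, we attach to a gallery the chain of lattices
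$$c_0\Lambda\supseteq\cdots\supseteq c_0\Lambda^{s_1}=c_1\Lambda^{s_1}\subseteq\cdots\subseteq c_1\Lambda\supseteq\cdots\subseteq c_l\Lambda.\tag{3}$$
Let $e$ be its number of steps. Each step has a fixed direction, and its quotient is a projective $R$-module of fixed rank.

## §3. A construction

In this Section we take $\Phi$ to be the set of odd integers in $[0,f-1]$, and we assume that $f\ge2eN+2$. We also assume that $K$ stabilizes a lattice of $V\otimes\mathbb A_E^p$ and acts trivially on it modulo some integer which is at least $3$ and prime to $p$.

Let $Z$ be the functor of galleries with $\sigma^f(c_l)=c_0$. The group $\Gamma$ acts on it. For $J\subseteq\{1,\dots,l\}$, let $Z_J$ be the subfunctor on which $c_{i-1}=c_i$ for all $i\notin J$.

**3.1. Theorem.** *There exists $f_0$, independent of $F$ and $K$, such that the following holds for $f\ge f_0$. There exists a normal projective $k$-scheme $X$ with effective Cartier divisors $\Delta_1,\dots,\Delta_l$ whose reduced intersections $X_J:=\bigcap_{i\notin J}\Delta_i$ have the following three properties:*

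**(a)** *the completed local ring of $X_J$ at each closed point admits a finite, radicial monomorphism into a power series ring over $k$ in $|J|$ variables;*

**(b)** *there exists an ample line bundle $M$ on $X$ whose class in $\operatorname{Pic}(X_J)\otimes\mathbb Q$ is, for each $J$, a linear combination of the $\Delta_i$ with $i\in J$;*

**(c)** *there exist a pro-étale $K$-torsor $X_\infty\to X$ and a morphism $\widetilde\Theta:Z\to X_\infty$ with $\widetilde\Theta(\gamma z)=\widetilde\Theta(z)\gamma^{-1}$ for $\gamma\in\Gamma$. The induced morphism $\Theta:Z\to X$ satisfies $\Theta^{-1}(X_J)=Z_J$, and it is injective on $\Gamma\backslash Z(k)$.*

The proof is carried out in Subsections 3.2 to 3.6. We first construct the perfection $\mathbf X$ of $X$.

**3.2. The moduli problem.** For $1\le j\le N$ we define a type $n^{(j)}$ as follows. We place the $\nu$-th step of (3) at one of the two indices $2e(j-1)+2\nu-2$ and $2e(j-1)+2\nu-1$. We take the odd index if the step goes up and the even one if it goes down. The entry of $n^{(j)}$ at this index is the rank of the step. All other entries are $0$.

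By repeating lattices, (3) becomes a chain indexed by $0,\dots,f$ that has the shape of (1) for the type $n^{(j)}$. We call it the *$j$-th chain* of the gallery. The $N$ supports are disjoint, and their union misses an odd and an even index.

Let $\mathbf X$ be the functor on perfect $k$-algebras that classifies the following data.

**(i)** Unitary abelian schemes $A_j$ of rank $d$ and type $n^{(j)}$, for $1\le j\le N$, with quasi-isogenies $u_j:A_1\to A_j$ that preserve the polarizations and with $u_1=1$. We use the $u_j$ to identify the rational realizations of the $A_j$.

**(ii)** Quasi-homomorphisms $\mu_\alpha:A_0\to A_1\boxtimes\cdots\boxtimes A_{a_\alpha}$. By 2.3 (b), their $\tau_0$-parts and $\bar\tau_0$-parts form a family $\mathbf m_D$ of $\varphi^f$-invariant tensors of $D[1/p]$, where $D:=D_0(A_1)$. We require that $(D,\mathbf m_D)$ is a $G$-lattice.

**(iii)** A $K$-orbit, invariant under the fundamental group of the base, of isometries $V\otimes\mathbb A_E^p\simeq H^p(A_1)$ that take each $m_\alpha$ to the realization of $\mu_\alpha$.

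**(iv)** A gallery $(c_0,\dots,c_l)$ in the twist of $LG/I$ by this $G$-lattice, such that $c_0$ is a reduction of the $L^+\mathcal G$-torsor to $I$ and $\varphi^f(c_l)=c_0$. We require that its $j$-th chain is $\Lambda_\bullet(A_j)$ for every $j$.

The isometries in (iii) form a $K$-torsor over $\mathbf X$. Let $\Delta_i$ be defined by $c_{i-1}=c_i$, and let $\mathbf X_J$ be the corresponding intersections.

**3.3. Lemma.** *The functor $\mathbf X$ is the perfection of a projective $k$-scheme.*

*Proof:* The data (i) and (iii) define a point of a product $\mathcal N$ of finite levels of $N$ unitary moduli schemes. It is projective by Lemma 2.2.1.

The $u_j$ and $\mu_\alpha$ have bounded denominators. Away from $p$ this follows from (iii). At $p$ it follows from (ii) and (iv), since these maps commute with $\varphi$ and the isomorphisms of 2.3 (b) have bounded denominators on $\mathcal N$. Their Rosati norms are fixed by (i) and (iii). Thus they are parameterized by a finite $\mathcal N$-scheme.

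The requirement in (ii) is closed by Fact 2.6. The choice of the orbit in (iii) is finite étale over an open and closed subscheme. The galleries form an iterated $\mathbb P^1$-bundle over a flag bundle, and the remaining conditions in (iv) are closed. $\square$

**3.4. The local structure.** We prove 3.1 (a). The argument is a Witt vector version of the one used for moduli of shtukas (cf. [31]). The point is to bound the $p$-th roots that occur. We fix $x\in\mathbf X(k)$.

**3.4.1. Deformations.** Let $R$ be a reduced, complete, noetherian local $k$-algebra with residue field $k$. Let
$$R_n:=R^{1/p^n},\qquad R_\infty:=\bigcup_nR_n,\qquad\mathbb W:=\bigcup_nW(R_n).$$
The ring $\mathbb W$ is local and henselian, and $\sigma$ is bijective on it. We have $\mathbb W/p^a=W(R_\infty)/p^a$ for all $a$. Hence lattices and integrality conditions over $\mathbb W$ are the same as over $W(R_\infty)$.

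Let $\widehat X(R_\infty)$ be the set of points of $\mathbf X(R_\infty)$ that lift $x$. The abelian schemes and quasi-homomorphisms of such a point are defined over some $R_n$. So we can evaluate their crystals on $\mathbb W$. By the proof of Fact 2.6 and Hensel's lemma, we can identify $(D,\mathbf m_D,c_0)$ with $(\Lambda\otimes\mathbb W,\mathbf m,I)$, in a way that lifts a fixed identification at $x$.

We write $\varphi^f=g^{-1}\sigma^f$ and $y:=\sigma^f(c_\bullet)$. We get a pair
$$(y,g)\in Y(R_\infty)\times G(\mathbb W[1/p])\quad\text{such that the last alcove of $y$ is $gI$.}\tag{4}$$
It lifts a fixed pair $(y_x,g_x)$. Let $\widehat I$ be the group of elements of $I(R_\infty)\cap\mathcal G(\mathbb W)$ that reduce to $1$ in $\mathcal G(W)$. A change of identification by $h\in\widehat I$ acts by
$$(y,g)\mapsto(\sigma^f(h)y,\ \sigma^f(h)gh^{-1}).$$

We check that $\widehat X(R_\infty)$ is the set of $\widehat I$-orbits of the pairs (4) that lift $(y_x,g_x)$. As the supports miss an odd and an even index, the $p$-divisible groups of $A_0$, of the $A_j$, and of their tensor products have neither slope $0$ nor slope $1$. So their deformations over $R_n$, and the homomorphisms between them, are classified by nilpotent displays. The module of such a display is the value of the crystal on $W(R_n)$. This is [36], Theorems 6 and 9, applied to the artinian quotients of $R_n$.

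Given $(y,g)$, the $j$-th chain of $\sigma^{-f}(y)$ and the operator $g^{-1}\sigma^f$ define a display over some $R_n$. It gives a deformation of $A_j[\mathfrak P^\infty]$, and we take the dual deformation at $\bar{\mathfrak P}$. The Serre–Tate theorem and the polarization give $A_j$ over $R_n$. The identity maps and the tensors $\mathbf m$ commute with $g^{-1}\sigma^f$. So they define quasi-homomorphisms of displays that lift the $u_j$ and the $\mu_\alpha$. These algebraize by Grothendieck's existence theorem. The datum (iii) lifts uniquely. This construction is inverse to the previous one.

**3.4.2. A normal form.** We choose a chart (2) that contains $y_x$. After multiplying $\theta$ on the right by an element of $I(k)$, we have $\theta(y_x)=g_x$. We show that for large $f$ each orbit contains exactly one pair of the form $(y,\theta(y))$.

Given $(y,g)$, we define $\Psi:\widehat I\to\widehat I$ by
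$$\Psi(a):=\theta(ay)^{-1}ag.$$
An element $h$ takes $(y,g)$ to the required form if and only if $a:=\sigma^f(h)$ satisfies $a=\sigma^f\Psi(a)$.

Let $R':=R_n$, with $n$ so large that $y$ has coordinates in $R'$ and $\theta(y)^{-1}g\in\mathcal G(W(R'))$. Let $\widehat I':=\widehat I\cap\mathcal G(W(R'))$. There exist integers $b_1$ and $b_2$, depending only on the data of 2.5 and 2.7, with the following two properties:

- the $p^{b_1}$-th powers of the coordinates of $ay$ are rational functions, regular along $a=1$, of the coordinates of $y$ and of finitely many Witt coordinates of the entries of $a$;
- the entries of $p^{b_2}\theta^{\pm1}$ lie in $W(k[t_1,\dots,t_l])$.

The first holds because the action of $I$ on $Y$ is given by a morphism between perfections of schemes of finite type.

Let $a\in\widehat I'$, and let $\mathfrak a$ be an ideal of $R'$. By the two properties, $p^{2b_2}\sigma^{b_1}\Psi(a)$ has entries in $W(R')$, and its class modulo $W(\mathfrak a)$ depends only on that of $a$. Since $p(w_0,w_1,\dots)=(0,w_0^p,w_1^p,\dots)$, the same is true of $\sigma^b\Psi(a)$, where $b:=b_1+2b_2$.

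We take $f_0:=\max(2eN+2,b+1)$. Then $\sigma^f\Psi$ maps $\widehat I'$ to itself. If $\mathfrak m$ is the maximal ideal of $R'$, it takes elements congruent modulo $W(\mathfrak m^j)$ to elements congruent modulo $W(\mathfrak m^{pj})$. So it has a unique fixed point. As this holds for all large $n$, the fixed point is also unique in $\widehat I$.

We have obtained a bijection between $\widehat X(R_\infty)$ and the set of lifts of $y_x$ to $Y(R_\infty)$. It is functorial in $R$ and respects the conditions $c_{i-1}=c_i$.

Let $\mathcal O$ be the completed local ring at $x$ of a reduced model of $\mathbf X_J$ of finite type. Applying the bijection to the universal points gives homomorphisms
$$\mathcal O\to k[[t_1,\dots,t_{|J|}]]^{1/p^n}\to\mathcal O^{1/p^{n'}}$$
which induce mutually inverse isomorphisms of the perfections. The first one is therefore finite, radicial, and injective. This proves 3.1 (a) for every such model.

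In particular, these models are geometrically unibranch, so normalization does not change the perfection. We take $X$ to be a normal projective model of $\mathbf X$ over which the $\Delta_i$ are defined.

**3.5. The ample class.** The alcove $c_0$ defines an $I$-torsor over $\mathbf X$, and the gallery defines an equivariant map from it to $Y$. We call a class in $\operatorname{Pic}(X)\otimes\mathbb Q$ *tautological* if it is a rational combination of classes that come from $I$-equivariant line bundles on $Y$.

By (1), the determinant of the Hodge bundle of $A_j$ is a combination of Frobenius twists of the determinants of the steps of (3) and of the reductions of its lattices modulo $p$. So it is tautological. The tower of bundles in the proof of Lemma 3.3 has a relatively ample tautological class. Hence some ample line bundle $M$ on $X$ is tautological.

For a character $\lambda$ of the maximal torus, let $\mathcal L_i(\lambda)$ be the class of the line bundle attached to the $I$-torsor $c_i$. The part of $Y$ that corresponds to $J$ is an iterated $\mathbb P^1$-bundle with sections $c_{i-1}=c_i$, for $i\in J$. So the tautological classes on $X_J$ are spanned by the $\Delta_i$ with $i\in J$ and by the $\mathcal L_0(\lambda)$.

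We now compute on $X_J$ modulo the span of these $\Delta_i$. For $i\in J$ we have $\mathcal L_i(\lambda)\equiv\mathcal L_{i-1}(s_i\lambda)$, as one sees on the open $I$-orbit of $P_{s_i}/I$. Hence $\mathcal L_l(\lambda)\equiv\mathcal L_0(w\lambda)$ for an element $w$ of the finite Weyl group. The condition $\varphi^f(c_l)=c_0$ gives $\mathcal L_0(\lambda)=p^f\mathcal L_l(\lambda)$. Thus $\mathcal L_0((1-p^fw)\lambda)\equiv0$. As $1-p^fw$ is invertible over $\mathbb Q$, we get $\mathcal L_0(\lambda)\equiv0$ for all $\lambda$. This proves 3.1 (b).

**3.6. End of the proof of Theorem 3.1.** Let $A_*:=V\otimes A_0$, taken up to isogeny and polarized by the quadratic form. We have $H^p(A_*)=V\otimes\mathbb A_E^p$ and $D_0(A_*)[1/p]=V\otimes L$, with $\varphi^f=\sigma^f$.

Let $z\in Z(R)$. Its $j$-th chain and the dual chain define a self-dual Dieudonné lattice in the isocrystal of $A_*$. Dieudonné theory over perfect rings ([22], Theorem 6.4) gives a unitary abelian scheme $A_j$ of type $n^{(j)}$ and a quasi-isogeny $A_*\to A_j$. This defines the $u_j$.

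Each vector of $V$ gives a quasi-homomorphism $A_0\to A_j$. By repeated use of Lemma 2.4, each $m_\alpha$ is the realization of a quasi-homomorphism $\mu_\alpha$. Together with the identity level structure and the gallery $z$, these data define $\widetilde\Theta(z)$. The equivariance and the equality $\Theta^{-1}(X_J)=Z_J$ are immediate.

We assume that $\Theta(z)=\Theta(z')$ for $z,z'\in Z(k)$. An isomorphism between the two sets of data is a unitary quasi-isogeny of $A_*$, that is, an element of the unitary group of $V\otimes E$. It fixes $m$ and the level orbit. So it lies in $G(F)\cap K=\Gamma$, and it takes $z$ to $z'$. This proves 3.1 (c). $\square$

## §4. Proofs of the main results

Subsections 4.1 and 4.2 prove the Basic Theorem. Subsections 4.3 to 4.5 compute the fundamental group of $X$ and replace $X$ by a smooth surface. Subsection 4.6 proves Theorem 1.3 and Corollary 1.4.

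**4.1. Proposition.** *Let $1\to T\to\Pi\to Q\to1$ be an exact sequence of pro-$\ell$ groups. We assume that:*

**(i)** *$Q$ is the pro-$\ell$ fundamental group of a compact Riemann surface of genus at least $2$;*

**(ii)** *$T$ is a free $\mathbb Z_\ell$-module of finite rank;*

**(iii)** *the representation of $Q$ on $T\otimes\overline{\mathbb Q}_\ell$ has an irreducible, self-dual constituent $\mathcal V$ of odd dimension with infinite image.*

*Then $\Pi$ is not of complex origin.*

*Proof:* We assume that $\Pi=\pi_1(Y)^{(\ell)}$, with $Y$ as in Definition 1.1.

The group $Q$ has a presentation with at least four generators and one relation. So $H^1(Q,\mathbb Q_\ell(\chi))\ne0$ for every continuous character $\chi:Q\to1+\ell\mathbb Z_\ell$. These groups inject into $H^1(\pi_1(Y),\mathbb Q_\ell(\chi))$. Thus the algebraic set of characters of $\pi_1(Y)$ with nonzero $H^1$ has a component of positive dimension through the trivial character.

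By [6] and [3], Chapter V, the existence of such a component implies that there is a surjective morphism $\psi:Y\to C$, with connected general fibre $Y_c$, onto a smooth curve of negative Euler characteristic. Let $C^\circ$ be a Zariski open subset over which $\psi$ is a fibre bundle. The group $\pi_1(Y)$ is the quotient of $\pi_1(\psi^{-1}C^\circ)$ by meridians, and these map to powers of loops around the points of $C\setminus C^\circ$. So we have an exact sequence
$$\pi_1(Y_c)\to\pi_1(Y)\to\pi_1^{\rm orb}(C)\to1$$
for an orbifold structure on $C$.

Let $T'$ be the closure of the image of $\pi_1(Y_c)$ in $\Pi$. It is normal and topologically finitely generated, and $\Pi/T'=\pi_1^{\rm orb}(C)^{(\ell)}$. An open normal subgroup of $\Pi/T'$ that meets the finite inertia groups trivially is the pro-$\ell$ fundamental group of a hyperbolic curve.

In the pro-$\ell$ fundamental group of a hyperbolic curve, a topologically finitely generated closed normal subgroup is trivial or open ([23], Theorem 1.5). We apply this twice. First, the abelian group $T$ has finite image in $\Pi/T'$. Second, the image of $T'$ in $Q$ is trivial, since otherwise it would be open and $\Pi/T'$ would be finite. So $T'$ is an open subgroup of $T$. Hence $\mathcal V$ is a constituent of the monodromy representation of $\pi_1(C^\circ)$ on $H_1(Y_c,\overline{\mathbb Q}_\ell)$.

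If $Y$ is not compact, we shrink $C^\circ$ and choose a smooth relative compactification. The kernel of $H_1(Y_c)\to H_1(\overline Y_c)$ is spanned by meridians, so it has finite monodromy. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. In all cases $\mathcal V$ is then a constituent of $\mathcal H\otimes\mathbb C$, where $\mathcal H$ is a variation of integral Hodge structures of type $\{(1,0),(0,1)\}$ on $C^\circ$ that is polarizable over $\mathbb R$.

The local system $\mathcal H\otimes\mathbb C$ is semisimple. Each irreducible constituent carries a polarizable complex variation of Hodge structures, unique up to a shift, and embeds in $\mathcal H\otimes\mathbb C$ as a subvariation ([13], Proposition 1.13). So it has at most two Hodge types.

This applies to all Galois conjugates of $\mathcal V$. They are self-dual, so by uniqueness their Hodge numbers are symmetric. As their dimension is odd, each has only one Hodge type and is therefore unitary. The sum of the corresponding isotypic components is defined over $\mathbb Q$. Its monodromy group is bounded and preserves a lattice, so it is finite. This contradicts (iii). $\square$

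**4.2. Proof of Theorem 1.2.** We take $F$ to be a totally real cubic field in which $p$ is inert, and $\Phi=\mathbb Z/3$. We choose a hermitian plane over $E$ of signature $(1,1)$ at the place $0$ and of signature $(2,0)$ at the other two places. A sufficiently small finite level of the corresponding moduli scheme is a nonempty smooth projective curve over $W$.

Let $C$ be a connected component of its special fibre, and let $A\to C$ be the universal abelian scheme. It has type $(1,0,0)$. We fix an embedding $E\hookrightarrow\overline{\mathbb Q}_\ell$, and let $\mathcal U$ be the resulting rank $2$ factor of $H^p(A)$. The specialization map on fundamental groups is surjective. So the monodromy group of $\mathcal U$ is the closure of an arithmetic lattice of $\mathrm{SU}(1,1)$, and it is Zariski dense in $\mathrm{SL}_2$. In particular, $C$ has genus at least $2$.

Let $A'$ be the pull back of $A$ by the absolute Frobenius of $C$. As the CM type is stable under $\sigma$, it is a unitary abelian scheme of type $(0,1,0)$. The relative Frobenius identifies $H^p(A')$ with $H^p(A)$, up to a scaling of the hermitian form. By Proposition 2.3 (a), we get an abelian scheme
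$$B:=A\boxtimes A'\to C$$
such that $T_\ell(B)\otimes\overline{\mathbb Q}_\ell$ contains $\mathcal U\otimes\mathcal U$. Hence it contains $\mathcal V:=\operatorname{Sym}^2\mathcal U$. This local system is self-dual of rank $3$. On every finite étale cover of $C$ it remains irreducible, with infinite monodromy. We replace $C$ by such a cover so that $B[\ell]$ is constant.

Let $\pi'$ be an open subgroup of $\pi_1(B)$. Its image in $\pi_1(C)$ is $\pi_1(C')$ for a finite étale cover $C'$ of $C$. By the homotopy exact sequence, the kernel of $\pi'\to\pi_1(C')$ is abelian. Let $T$ be its pro-$\ell$ part.

The covers $[\ell^n]:B\to B$ define a homomorphism from $\pi_1(B)$ to the affine group of $T_\ell(B)$. Its image is a pro-$\ell$ group, and it identifies $T$ with an open subgroup of $T_\ell(B)$. So $T$ injects into $\pi'^{(\ell)}$, and we have an exact sequence
$$1\to T\to\pi'^{(\ell)}\to\pi_1(C')^{(\ell)}\to1.$$
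By Proposition 4.1, $\pi'^{(\ell)}$ is not of complex origin. Therefore $\pi'^{(p')}$ is not of complex origin either.

We take $S$ to be a smooth surface in $B$ cut out by successive smooth hyperplane sections. Then $\pi_1(S)=\pi_1(B)$ by the Lefschetz theorem ([17], Exp. XII, Corollary 3.5). $\square$

From now on $X$ is as in Theorem 3.1. Let $X^{(1)}$ be the union of the curves $X_{\{i\}}$.

**4.3. Proposition.** *If $X'\to X$ is finite étale and $X'$ is connected, then the inverse image of $X^{(1)}$ in $X'$ is nonempty and connected.*

*Proof:* Let $X'_J$ be the inverse image of $X_J$. By 3.1 (a), its connected components are irreducible of dimension $|J|$. We write $M=\sum_{i\in J}a_{J,i}\Delta_i$ on $X_J$.

For a $|J|$-cycle $T$ on $X'_J$, let $\nu(T)$ be the degree of $\prod_{i\in J}\Delta_i\cdot T$. By induction on $|J|$ we have
$$M^{|J|}\cdot T=\kappa_J\,\nu(T),\qquad\text{where }\kappa_\emptyset=1,\quad\kappa_J=\sum_{i\in J}a_{J,i}\,\kappa_{J\setminus\{i\}}.\tag{5}$$
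Let $T$ be a component of $X'_J$. All intersections are proper, so $\nu(T)\ge0$. As $M$ is ample, (5) gives $\kappa_J>0$ and $\nu(T)>0$. In particular, $T$ meets $X'_\emptyset$.

We assume that $j:=|J|\ge2$, and we show that $\partial T:=T\cap\bigcup_{i\in J}\Delta_i$ is connected. Let $P$ be a connected component of $\partial T$. Let $M_P$ be the part of the divisor $\sum a_{J,i}\Delta_i|_T$ which is supported on $P$. Let $\nu_P$ be the contribution of the points of $P$ to $\nu(T)$. It is positive, because $P$ contains a component of some $X'_{J\setminus\{i\}}$.

For distinct components $P$ and $P'$ we have $M_P\cdot M_{P'}\cdot M^{j-2}=0$. Hence, by (5),
$$M_P^2\cdot M^{j-2}=M_P\cdot M^{j-1}=\kappa_J\,\nu_P>0.$$
The Hodge index theorem on $T$ excludes two orthogonal classes of positive square. So $\partial T$ is connected.

We now show by induction on $j\ge1$ that the part of $T$ above $X^{(1)}$ is connected. This is clear for $j=1$. For $j\ge2$ this part lies in $\partial T$, which is a connected union of components of dimension $j-1$. If two of these meet, then they share a component of a smaller stratum, and hence a point of $X'_\emptyset$. This completes the induction. The case $T=X'$ is the Proposition. $\square$

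**4.4. The fundamental group of $X$.** The set $Z_\emptyset$ is the set of chambers of the building $\mathcal B$ of $G(F_p)$. The scheme $Z_{\{i\}}$ is a disjoint union of perfect projective lines, one for each panel of $\mathcal B$ of type $s_i$. Such a line meets $Z_\emptyset$ in the chambers of its panel. Let $Z^{(1)}$ be the union of all these lines. It is connected.

The image of each line under $\Theta$ is a component of $X_{\{i\}}$. Every component of $X_{\{i\}}$ that meets $\Theta(Z_\emptyset)$ is obtained in this way. So $\Theta(Z^{(1)})$ is a connected component of $X^{(1)}$. Let $X^\circ$ be the component of $X$ that contains it. By Proposition 4.3 we have $X^\circ\cap X^{(1)}=\Theta(Z^{(1)})$.

**4.4.1. Lemma.** *Let $s\ne s'$ be simple affine reflections and let $J:=\{i\mid s_i\in\{s,s'\}\}$. Then $Z_J$ is a disjoint union of connected, simply connected schemes, indexed by the residues of $\mathcal B$ of type $\{s,s'\}$.*

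*Proof:* All alcoves of a gallery in $Z_J$ have the same image in $LG/P_{s,s'}$. This image is fixed by $\sigma^f$, so it is a residue of $\mathcal B$. Let $\mathcal F$ be the flag variety of the corresponding reductive quotient. Let $\mathcal Y\to\mathcal F\times\mathcal F$ be the Bott–Samelson variety of the subword given by $J$, with its map $(c_0,c_l)$.

The part of $Z_J$ in question is the perfection of the inverse image $P$ of the graph $c_0=\mathrm{Frob}^f(c_l)$. As $c_0:\mathcal Y\to\mathcal F$ is smooth and Frobenius has zero differential, $P$ is smooth and projective.

By the choice of the word, $\mathcal Y$ surjects onto $\mathcal F\times\mathcal F$. Over the open orbit it is a Zariski locally trivial bundle, because the stabilizer is a split torus. Let $P_0$ be the fibre. The product of $P_0$ with the open Schubert cell is open in an iterated $\mathbb P^1$-bundle, so it is irreducible and rational.

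By Zariski's connectedness theorem all fibres of $\mathcal Y\to\mathcal F\times\mathcal F$ are connected. Hence $P$ is connected. The graph of Frobenius meets the open orbit by Lang's theorem. So $P$ is birational to $\mathcal F\times P_0$, which is rational. A smooth projective rational variety is simply connected. $\square$

**4.4.2. The two epimorphisms.** Let $X'\to X^\circ$ be finite étale. Its pull back to each line of $Z^{(1)}$ is trivial. This defines a parallel transport of its fibres along chains of lines.

By Lemma 4.4.1, the transport is trivial along every closed chain contained in a residue of rank two. In particular, it does not depend on the line chosen between two adjacent chambers. Buildings are simply $2$-connected ([29], Theorem 4.3). So the transport is trivial along all closed chains.

Therefore the set $\Omega$ of lifts of $\Theta|_{Z^{(1)}}$ to $X'$ is identified with one fibre of $X'$. The group $\Gamma$ acts on $\Omega$, functorially in $X'$. This defines a homomorphism $\widehat\Gamma\to\pi_1(X^\circ)$.

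The images of the lifts are closed, and they cover the inverse image of $X^{(1)}$. By the injectivity in 3.1 (c), two of these images meet only if the lifts lie in the same $\Gamma$-orbit. If $X'$ is connected, Proposition 4.3 thus shows that $\Gamma$ is transitive on $\Omega$. So $\widehat\Gamma\to\pi_1(X^\circ)$ is surjective.

The torsor $X_\infty$ defines a homomorphism $\pi_1(X^\circ)\to K$. By 3.1 (c), its restriction to $\Gamma$ is the inclusion. It is surjective by strong approximation.

**4.5. Lemma.** *There exists a smooth projective surface $S$ over $k$ with $\pi_1(S)\simeq\pi_1(X^\circ)$.*

*Proof:* We call a normal variety *pure* if, on each of its open subschemes, finite étale covers extend across closed subsets of codimension at least $2$.

Every variety which is smooth over $X^\circ$ is pure. Indeed, by 3.1 (a) its completed local rings at closed points are universally homeomorphic to regular ones. The assertion then follows from the Zariski–Nagata theorem, since normalization commutes with completion.

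Let $k'$ be an algebraically closed extension of $k$ of large transcendence degree. Let
$$X^\circ_{k'}=S_l\supset S_{l-1}\supset\cdots\supset S_2$$
be successive hyperplane sections whose coefficients are algebraically independent over $k$. They are normal by Seidenberg's theorem.

They are also pure. The universal family of such sections is smooth over $X^\circ$. By the topological invariance of the étale site, a finite étale cover of an open subscheme of $S_j$ descends to a finite separable extension of the function field of the parameter space. It therefore spreads out to an open subscheme of an étale base change of the universal family, and this base change is pure.

The depth and purity hypotheses of [17], Exp. XII, Corollary 3.5 hold for $S_{j-1}\subset S_j$ if $j\ge3$, as both are normal and $S_j$ is pure. Hence $\pi_1(S_2)=\pi_1(X^\circ)$.

Let $\widetilde S\to S_2$ be a resolution which is an isomorphism over the regular locus. We have epimorphisms
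$$\pi_1(S_2^{\rm reg})\to\pi_1(\widetilde S)\to\pi_1(S_2).$$
Their composite is an isomorphism by purity. Thus $\pi_1(\widetilde S)=\pi_1(X^\circ)$.

We spread out $\widetilde S\to X^\circ$ to a smooth projective family over a $k$-variety, and we let $S$ be a closed fibre. The isomorphism $\pi_1(\widetilde S)\to\pi_1(X^\circ)$ factors through the specialization epimorphism onto $\pi_1(S)$. Hence $\pi_1(S)=\pi_1(X^\circ)$. $\square$

**4.6. Proofs of Theorem 1.3 and Corollary 1.4.** The first part of Theorem 1.3 follows from Subsubsection 4.4.2 and Lemma 4.5.

For the listed types, the congruence kernel is central when the rank at the inverted places is at least $2$ ([25], §9.5). It is then dual to the metaplectic kernel. By the main theorem of [26], the latter is trivial if one of the inverted places is nonarchimedean and isotropic, or is real with a group of points that is not simply connected. The first case applies to $\Gamma$. So $\widehat\Gamma=K$, which ends the proof of Theorem 1.3.

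For Corollary 1.4, let $G$ be the group over $\mathbb Q$ of type $G_2$, $F_4$, or $E_8$ that is compact over $\mathbb R$. It is split at all primes. Let $F$, $K$, and $S$ be as in Theorem 1.3. Let $G'$ be the form of $G_F$ that is split at one real place and compact at the others. It has the same group of finite adelic points as $G_F$.

The group $\Gamma':=G'(F)\cap(K\times\mathcal G(O_{F_p}))$ is a cocompact lattice in the split real group. By the second case above, $\widehat{\Gamma'}=K\times\mathcal G(O_{F_p})$. The last factor is generated by its root subgroups, which are pro-$p$ groups. Hence
$$\Gamma'^{(p')}=K^{(p')}=\pi_1(S)^{(p')}.\qquad\square$$

**4.7. Remarks.** **(a)** Theorem 1.3 requires a large residue field. It says nothing about lattices in $G(\mathbb Q_p)$.

**(b)** We do not know whether the groups $\Gamma'^{(p')}$ of Corollary 1.4 are of complex origin. Proposition 4.1 does not apply to them, as they have no surface group quotient.
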